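\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Ind}{\mathrm{Ind}}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The residual spectrum of $\Sp_{2n}$ and $\SO_{2n+1}$]{Poles of Eisenstein series and the residual spectrum of symplectic and odd orthogonal groups}
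\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the residual spectrum of the split groups $\Sp_{2n}$ and $\SO_{2n+1}$ over a number field, for every Arthur parameter and with no condition at the archimedean places. It is spanned by simple residues of Eisenstein series induced from a Speh representation and a square-integrable representation. There is one family of residues for each block $(\tau,b)$, $b\geq 2$, of the parameter, such that $L(\frac12,\tau\times\tau')\neq 0$ for all blocks $(\tau',b-1)$. The residues are tensor products of images of local intertwining operators, normalized by the Arthur parameter, and we prove that these operators are holomorphic also at the archimedean places. For representations with a strong lift to $\GL_N$, we show that cuspidality is equivalent to the vanishing of certain central values.
\end{abstract}

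\section{Introduction}

Let $F$ be a number field, with ring of adeles $\BA$, and let $G_n$ be one of the split groups $\Sp_{2n}$, $\SO_{2n+1}$. Put $N=2n+1$ in the first case and $N=2n$ in the second. For a unitary cuspidal representation $\tau$ of $\GL_d(\BA)$, let $\Delta(\tau,b)$ be the corresponding Speh representation of $\GL_{db}(\BA)$. By Moeglin and Waldspurger \cite{MW89}, the residual spectrum of general linear groups consists of the $\Delta(\tau,b)$ with $b\geq 2$. Ginzburg and Soudry \cite{GS24} find the poles of the Eisenstein series induced from two Speh representations. Here, we consider Eisenstein series on $G_n(\BA)$, induced from a Speh representation and an arbitrary square-integrable representation. We use their poles to answer for $G_n$ the question which \cite{MW89} answers for $\GL_n$: which part of the discrete spectrum is not cuspidal?

Arthur \cite{A13} writes the discrete spectrum of $G_n$ as a sum of spaces $L^2_\psi$, indexed by discrete parameters
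$$
\psi=(\tau_1,b_1)\boxplus\cdots\boxplus(\tau_r,b_r).
$$
He also gives the list $\Pi(\psi)$ of irreducible summands of $L^2_\psi$. His theorem does not separate the cuspidal summands from the residual ones.

Let $(\tau,b)$ be a block of $\psi$. We call it \emph{free} if $b\geq 2$ and
$$
L(\tfrac12,\tau\times\tau')\neq 0,\ \ \text{for every block } (\tau',b-1) \text{ of }\psi.
$$
For $b\geq 2$, let $\psi_{\tau,b}$ be the parameter of $G_{n-d}$ obtained by replacing $(\tau,b)$ with $(\tau,b-2)$, or by deleting it when $b=2$. This parameter may contain a block twice, and $\Pi(\psi_{\tau,b})$ is still defined by Arthur's formula. Let $\CN(s,\tau_v,\pi_v)$ be the standard intertwining operator on $\tau_v|\cdot|^s\rtimes\pi_v$, normalized by the $L$-factors of the \emph{Arthur} parameter of $\pi_v$. See Sec. 2. Our main result is

\begin{thm}\label{thm A}
Let $\psi$ be a discrete parameter of $G_n$. The orthogonal complement of the cusp forms in $L^2_\psi$ is a sum of subspaces $\CR_{\tau,b}$, one for each free block $(\tau,b)$ of $\psi$, and
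\begin{equation}\label{1.1}
\CR_{\tau,b}\cong\bigoplus_{\pi'\in\Pi(\psi_{\tau,b})}\ \bigotimes_v{}'\ \Im\,\CN(\tfrac{b-1}{2},\tau_v,\pi'_v).
\end{equation}
In particular, if $\psi$ has no free block, then $L^2_\psi$ consists of cusp forms.
\end{thm}

The space $\CR_{\tau,b}$ consists of residues at a simple pole. If $(\tau,b-2)$ is not a block of $\psi$, the Eisenstein series is attached to $\tau|\cdot|^s\rtimes L^2_{\psi_{\tau,b}}$, and the pole is at $s=\frac{b-1}{2}$. Otherwise, it is attached to $\Delta(\tau,b-1)|\cdot|^s\rtimes L^2_{\psi^-}$, where $\psi^-$ is obtained by deleting both blocks, and the pole is at $s=\frac12$. The right side of \eqref{1.1} makes sense because of the following local theorem.

\begin{thm}\label{thm B}
Let $v$ be any place. Let $\tau$ be an irreducible, unitary, generic representation of $\GL_d(F_v)$, and let $\pi$ lie in a local Arthur packet of $G_m(F_v)$. Then $\CN(s,\tau,\pi)$ is holomorphic for $\Re(s)\geq\frac12$. If $\tau$ is tempered, it is holomorphic for $\Re(s)>0$.
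\end{thm}

At finite places, this is essentially a theorem of Moeglin \cite{M10}, which we use. Our contribution is the archimedean case.

Say that a summand $\pi$ of $L^2_\psi$ has a \emph{strong lift} if, at every place, the Langlands parameter of $\pi_v$ is that of the isobaric representation $\boxplus_i\Delta(\tau_i,b_i)$. For such $\pi$, the local conditions in Theorem \ref{thm A} disappear.

\begin{thm}\label{thm C}
Assume that $\pi\subset L^2_\psi$ has a strong lift. Then $\pi$ is cuspidal iff for every block $(\tau,b)$ of $\psi$ with $b\geq 2$, there is a block $(\tau',b-1)$ with $L(\frac12,\tau\times\tau')=0$.
\end{thm}

As a consequence, the exponents of the Satake parameters of a cuspidal representation with a strong lift are smaller than $\sqrt{N/3}$ (Cor. \ref{cor 7.1}). For general cusp forms, such as Ikeda lifts, they grow linearly with $N$.

The closest earlier work is that of Moeglin \cite{M08}, \cite{M10}, \cite{M11}. The shape of the answer is due to her: the use of these Eisenstein series, the role of the central values, and the normalization by the Arthur parameter. In \cite{M11}, she computes the residues and obtains a cuspidality criterion for representations with cohomology at infinity. Theorem \ref{thm A} has no such restriction, and allows singular and non-integral infinitesimal characters.

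The other results that we know of restrict the rank, the cuspidal support or the ramification. See \cite{Ki95} for $\Sp_4$, \cite{JLZ13} for induction from a Speh representation and a generic cuspidal representation, and \cite{M91}, \cite{DHO22}, \cite{KO22}, \cite{H26} for the unramified spectrum supported on the Borel subgroup. For unitary groups, in the cohomological range, see \cite{G26}. For general linear groups, the subject of \cite{GS24} is pursued in \cite{B26}, \cite{GS26}.

Here is the plan of the proof. In Sec. 3, we find the possible first exponents of a form in $L^2_\psi$, by combining Langlands' combinatorial lemma, used as in \cite{F98}, with a count of segments. In Sec. 4, we prove Theorem \ref{thm B} by a global argument. The idea is to place the archimedean data at \emph{both} infinite places of an auxiliary number field, so that the signs in Arthur's formula cancel, and to take the inducing cuspidal representation not self-dual. The global operator is then holomorphic. A local pole would have to be cancelled by the vanishing of a central $L$-value, and we exclude this by Rohrlich's theorem on cyclotomic twists. In Sec. 5, we show that the residue map is adjoint to a constant term, using truncated inner products, as in \cite{JLR99}. Theorems \ref{thm A} and \ref{thm C} are deduced in Sec. 6 and 7.

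We note the limits of these results. They rest on \cite{A13}, and inherit its dependence on the twisted weighted fundamental lemma (see \cite{AGIKMS}). Also, \eqref{1.1} is a description by images of local operators. At finite places, these images are studied in \cite{M11}. We do not compute their Langlands parameters at archimedean places, beyond Lemma \ref{lem 2.1}.

\vspace{0.4cm}
\noindent{\bf Some notation.} We write $|\cdot|$ for $|\det\cdot|$, and $\times$, $\rtimes$ for normalized parabolic induction. The standard parabolic subgroup of $G_n$ with Levi part $M_c=\GL_c\times G_{n-c}$ is $P_c$, and $\varpi_c$ is the weight given by the determinant of $\GL_c$. We fix a standard maximal compact subgroup $K$. Automorphic forms are $K$-finite, and $L^2_\psi$ stands for a space of automorphic forms. Constant terms $\varphi_Q$ are normalized by $\delta_Q^{-1/2}$. Global $L$-functions are complete. We put $\rho=\wedge^2$ for $\Sp_{2n}$, and $\rho=\mathrm{Sym}^2$ for $\SO_{2n+1}$. A \emph{unit} is a holomorphic, nowhere vanishing, scalar function of the parameters.

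\section{Arthur packets and normalized intertwining operators}

In this section, we state the results that we use from the literature, and prove one local lemma.

\subsection{Global parameters}
A parameter of $G_n$ is a formal sum $\psi=\boxplus_i\, m_i(\tau_i,b_i)$ of distinct pairs, called blocks. Here, $\tau_i$ is a self-dual cuspidal representation of $\GL_{d_i}(\BA)$, and $\sum m_id_ib_i=N$. One requires that $L(s,\tau_i,\rho)$ has a pole at $s=1$ iff $b_i$ is even. For $\Sp_{2n}$, one also requires that the central characters satisfy $\prod\omega_{\tau_i}^{m_ib_i}=1$. The parameter is discrete if all $m_i=1$.

The component group of $\psi$ is generated by commuting involutions $z_i$, one for each block. Arthur's character is
\begin{equation}\label{2.1}
\epsilon_\psi(z_i)=\prod_j\epsilon(\tfrac12,\tau_i\times\tau_j)^{m_j\min(b_i,b_j)}.
\end{equation}
See \cite{CL19}, Sec. 8.3.5. The root numbers are $\pm1$, and they are $1$ when $\tau_i,\tau_j$ are both orthogonal or both symplectic. Fix a Whittaker datum. Let $\Pi(\psi)$ be the multiset of $\pi=\otimes\pi_v$, with $\pi_v$ in the local packet $\Pi_{\psi_v}$, unramified for almost all $v$, such that $\prod_v\langle\cdot,\pi_v\rangle=\epsilon_\psi$. We use the following two facts.

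\smallskip
(A1) The discrete spectrum is the sum of the spaces $L^2_\psi$, over discrete $\psi$, and $L^2_\psi\cong\bigoplus_{\pi\in\Pi(\psi)}\pi$ (\cite{A13}, Theorem 1.5.2). We put $\CA_\psi=L^2_\psi$.

(A2) Let $\psi=\psi^-\boxplus 2(\tau,c)$, where $\psi^-$ is discrete and does not contain $(\tau,c)$. Let $\CA_\psi$ be the space of values at $t=0$ of the Eisenstein series attached to $\Delta(\tau,c)|\cdot|^t\rtimes L^2_{\psi^-}$. Then $\CA_\psi\cong\bigoplus_{\pi\in\Pi(\psi)}\pi$.
\smallskip

Indeed, by the local intertwining relation and the sign lemma (\cite{A13}, Sec. 2.4, 4.2, Lemma 4.3.1, and \cite{AGIKMS}), the global intertwining operator at $t=0$ acts on a summand $\pi$ by $\epsilon_\psi(z)\prod_v\langle z,\pi_v\rangle$, where $z$ corresponds to $(\tau,c)$. The Eisenstein series is zero on the $(-1)$-eigenspace and injective on the $(+1)$-eigenspace.

We also recall the following facts on $L(s,\tau\times\tau')$, for unitary cuspidal $\tau,\tau'$ (\cite{JS81}, \cite{Sh81}, \cite{MW89}). It has no zeros in $\Re(s)\geq1$, nor in $\Re(s)\leq 0$. On the real line, it has poles only when $\tau'=\tau^\vee$, and then these are simple poles at $0$ and $1$.

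\subsection{Local packets}
The local parameters which we consider, among them the localizations of global ones, have the form
$$
\psi=\psi_0\oplus\bigoplus_j\big(\phi_j|\cdot|^{e_j}\boxtimes S_{b_j}\oplus\phi_j^\vee|\cdot|^{-e_j}\boxtimes S_{b_j}\big),\qquad 0\leq e_j<\tfrac12 .
$$
Here, $\phi_j$ corresponds to a unitary discrete series $\delta_j$, and $S_b$ is the irreducible $b$-dimensional representation of $\mathrm{SL}_2(\BC)$. The part $\psi_0$ is of \emph{good parity}: it is a sum of bounded irreducible representations, each of the type of the dual group. Let $\phi_\psi$ be the Langlands parameter obtained by replacing each $S_b$ with $|\cdot|^{\frac{b-1}{2}}\oplus\cdots\oplus|\cdot|^{\frac{1-b}{2}}$. By members of $\Pi_\psi$, we mean irreducible constituents.

\smallskip
(A3) Each $\pi\in\Pi_\psi$ is a constituent of $\big(\times_j\Delta(\delta_j,b_j)|\cdot|^{e_j}\big)\rtimes\pi_0$, for some $\pi_0\in\Pi_{\psi_0}$. For archimedean $v$, $\pi_0$ has the infinitesimal character of $\phi_{\psi_0}$. For finite $v$, the general linear factors of the cuspidal support of $\pi_0$ are real twists of self-dual representations. See \cite{A13}, Sec. 1.5, 2.4, and \cite{X17}.

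(A4) The $L$-packet $\Pi_{\phi_\psi}$ is contained in $\Pi_\psi$, each member occurring once. Its members are the Langlands quotients attached to the representations $\sigma$ in the tempered packet of the bounded part of $\phi_\psi$. The character of such a quotient is the pull back of that of $\sigma$, and it is trivial for generic $\sigma$. See \cite{A13}, Prop. 7.4.1 and its proof.

\subsection{The operators $\CN(s,\tau,\pi)$}
Let $\tau$ be an irreducible, unitary, generic representation of $\GL_d(F_v)$. Then
\begin{equation}\label{2.2}
\tau=\delta'_1|\cdot|^{e'_1}\times\cdots\times\delta'_h|\cdot|^{e'_h},\qquad |e'_i|<\tfrac12,
\end{equation}
with unitary discrete series $\delta'_i$. For $\pi\in\Pi_\psi$, let $M(s)$ be the standard operator from $\tau|\cdot|^s\rtimes\pi$ to $\tau^\vee|\cdot|^{-s}\rtimes\pi$. Put
$$
\CN(s,\tau,\pi)=r(s,\tau,\psi)^{-1}M(s),\qquad r(s,\tau,\psi)=\frac{L(s,\tau\times\phi_\psi)L(2s,\tau,\rho)}{L(s+1,\tau\times\phi_\psi)L(2s+1,\tau,\rho)}.
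$$
We omit the epsilon factors, which are units. These normalizations are multiplicative in the inducing data, and the usual cocycle relations hold up to units.

Let $\psi$ be a global parameter, $\tau$ a unitary cuspidal representation, and $\pi\subset\CA_\psi$. By the Gindikin--Karpelevich formula, the global operator on $\tau|\cdot|^s\rtimes\pi$ is, up to a unit,
\begin{equation}\label{2.3}
M(s)=r(s,\tau,\psi)\bigotimes_v\CN(s,\tau_v,\pi_v),
\end{equation}
\begin{equation}\label{2.4}
r(s,\tau,\psi)=\frac{L(2s,\tau,\rho)}{L(2s+1,\tau,\rho)}\prod_i\left(\frac{L(s-\frac{b_i-1}{2},\tau\times\tau_i)}{L(s+\frac{b_i+1}{2},\tau\times\tau_i)}\right)^{m_i}.
\end{equation}

We quote two local results.

\smallskip
(N1) For unitary discrete series $\delta,\delta'$, the normalized operator from $\Delta(\delta,b)|\cdot|^y\times\Delta(\delta',b')$ to $\Delta(\delta',b')\times\Delta(\delta,b)|\cdot|^y$ is holomorphic for $\Re(y)>-\frac12$ (\cite{MW89}, I.8--I.10).

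(N2) Let $v$ be finite, $\delta$ a self-dual discrete series, $\psi_0$ of good parity and $\pi_0\in\Pi_{\psi_0}$. Then $\CN(s,\delta,\pi_0)$ is holomorphic at every real $s>0$. This is the main theorem of \cite{M10}. The packets used there are those of Arthur, by \cite{X17}.

\begin{lem}\label{lem 2.1}
Let $\pi\in\Pi_{\phi_\psi}$. Let $s_0$ be real, with $s_0+e_i'>0$ for all $i$ in \eqref{2.2}. Then $\CN(s,\tau,\pi)$ either has a pole at $s_0$, or has a nonzero value there. In the second case, its image has as a subquotient the Langlands quotient $J$, obtained by adding the $\delta'_i|\cdot|^{s_0+e'_i}$ to the Langlands data of $\pi$.
\end{lem}

\begin{proof}
Write $\pi$ as the image of the long intertwining operator $X\to X^-$, where $X$ is a standard module. Insert the $\delta'_i|\cdot|^{s+e'_i}$ among the inducing data of $X$, so that the exponents decrease at $s=s_0$, and call the result $Y_s$. Since $\phi_\psi$ is the Langlands parameter of $\pi$, the normalized long operator of $Y_s$ factors, up to a unit, as
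$$
Y_s\to\tau|\cdot|^s\rtimes X\twoheadrightarrow\tau|\cdot|^s\rtimes\pi\xrightarrow{\ \CN\ }\tau^\vee|\cdot|^{-s}\rtimes\pi\hookrightarrow\tau^\vee|\cdot|^{-s}\rtimes X^-\to Y_s^-.
$$
The first and last arrows are products of operators as in (N1), with $y\geq0$ at $s_0$. Hence they are holomorphic there. The composition is holomorphic at $s_0$, with image $J$. Both assertions follow.
\end{proof}

\section{Constant terms of square-integrable automorphic forms}

In this section, we find how the cuspidal exponents of a form in $L^2_\psi$ can begin.

\subsection{Supports and segments}
We consider finite multisets $S$ of representations $\tau|\cdot|^e$, where $\tau$ is unitary cuspidal on some $\GL_d(\BA)$, and $e$ is real. We write them additively, and denote by $e(S)$ the sum of the numbers $de$. A \emph{segment} is a multiset
$$
\tau[y,y']=\{\tau|\cdot|^{y},\tau|\cdot|^{y+1},\dots,\tau|\cdot|^{y'}\}.
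$$
Its center is $\frac{y+y'}{2}$, and we call the segment negative if its center is negative. By \cite{MW89}, the cuspidal supports of the essentially square-integrable automorphic representations of general linear groups are the segments.

For a parameter $\psi$, put $\Sigma(\psi)=\sum m_i\,\tau_i[\frac{1-b_i}{2},\frac{b_i-1}{2}]$. Let $m_S(\cdot)$ denote multiplicity in $S$. Then, for $y\in\frac12\BZ$, $y\geq0$, the multiplicity of the block $(\tau,2y+1)$ in $\psi$ is
\begin{equation}\label{3.1}
m_{\Sigma(\psi)}(\tau|\cdot|^y)-m_{\Sigma(\psi)}(\tau|\cdot|^{y+1}).
\end{equation}

The space of automorphic forms is a direct sum over cuspidal supports (\cite{MW95}, III.3.2). To a cuspidal support $(S,\sigma)$ of $G_n$, with $\sigma\subset L^2_{\psi'}$, attach the multiset $\Sigma=S+S^\vee+\Sigma(\psi')$. We say that the corresponding forms have \emph{support} $\Sigma$. On $\GL_c$, support means cuspidal support. By \cite{JS81}, different supports give different generalized Hecke eigenvalues at infinitely many places. The square-integrable forms with support $\Sigma(\psi)$ are those in $L^2_\psi$.

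Let $\varphi$ have support $\Sigma$. Then $\varphi_{P_c}=\sum_S\varphi_S$, where $\varphi_S$ has support $S$ on $\GL_c$ and support $\Sigma-S-S^\vee$ on $G_{n-c}$. We say that $S$ is \emph{initial} for $\varphi$ if $\varphi_S\neq0$. We use the same word for the first block of a maximal parabolic subgroup of a general linear group. On a Levi subgroup, square-integrability is understood modulo the center, and we allow unramified twists and polynomial factors in the central variables.

\begin{lem}\label{lem 3.1}
Let $\varphi$ be an automorphic form with a given support, which is not square-integrable.

1. If $\varphi$ is on $G_n$, with support $\Sigma$, then there are segments $D_1,\dots,D_r$, $r\geq1$, with centers $e_1\geq\dots\geq e_r\geq0$, and a discrete parameter $\psi'$, such that
$$
\Sigma=\textstyle\sum_j(D_j+D_j^\vee)+\Sigma(\psi'),
$$
and both $D_1$ and $\sum_jD_j$ are initial for $\varphi$.

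2. If $\varphi$ is on $\GL_c$, then its support is a sum of $r\geq2$ segments $D_j$, with centers $e_1\geq\dots\geq e_r$, and $D_1$ is initial for $\varphi$.
\end{lem}

\begin{proof}
For a standard parabolic subgroup $Q$, let $C_Q$ be the closed positive chamber in $\fa_Q^*$. Consider the pairs $(Q,\lambda)$, where $\lambda$ is an exponent of $\varphi$ along $Q$ and $\Re\lambda\in C_Q$. The whole group gives such a pair. Choose one with $\|\Re\lambda\|$ maximal, and then with $Q$ minimal. We claim that the $\lambda$-component of $\varphi_Q$ is square-integrable on $M_Q$.

Otherwise, by Langlands' criterion (\cite{MW95}, I.4.11), there are $Q'\subset Q$ of corank one, and an exponent $\nu$ along $Q'$, with $\Re\nu=\Re\lambda+t\varpi^Q$, $t\geq0$. Here, $\varpi\in C_{Q'}$ is the fundamental weight which defines $Q'$ in $Q$, and $\varpi^Q$ is its projection orthogonal to $\fa_Q^*$. The case $t=0$ contradicts the minimality of $Q$.

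Let $t>0$, and let $\mu$ be the point of $C_{Q'}$ nearest to $\Re\nu$. It is the orthogonal projection of $\Re\nu$ to $\fa_R^*$, for some $R\supset Q'$. Hence it is the real part of an exponent along $R$. Since $(\Re\nu-\Re\lambda,\varpi)>0$, the point $\Re\lambda$ is not the nearest one. Both $\mu$ and $\Re\lambda$ are orthogonal projections of $\Re\nu$, and so $\|\mu\|>\|\Re\lambda\|$. This contradiction proves the claim.

By our assumption, $Q$ is proper. The lemma now follows from \cite{MW89} and (A1), applied to $M_Q$.
\end{proof}

\begin{lem}\label{lem 3.2}
Let $\varphi$ be square-integrable on $G_n$. Then every initial multiset of $\varphi$ is a sum of negative segments.
\end{lem}

\begin{proof}
By Langlands' criterion, $e(S)<0$ for every initial $S$. If $\varphi_S$ is square-integrable on $\GL_c$, then $S$ is a segment, and we are done. Otherwise, apply Lemma \ref{lem 3.1}(2) to $\varphi_S$. The segment $D_1$ is initial for $\varphi$, and hence $0>e_1\geq\dots\geq e_r$.
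\end{proof}

\subsection{The first exponents in $L^2_\psi$}
Let $\psi$ be discrete, and let $(\tau,b)$ be a block of $\psi$, with $b\geq2$ and $\tau$ on $\GL_d$. Put $x=\frac{b-1}{2}$. We distinguish two cases.

\smallskip
\emph{Case I:} $(\tau,b-2)$ is not a block of $\psi$. This includes $b=2$. Put $k=1$, $s_0=x$ and $\psi^-=\psi_{\tau,b}$.

\emph{Case II:} $(\tau,b-2)$ is a block of $\psi$. Put $k=b-1$ and $s_0=\frac12$, and let $\psi^-$ be obtained by deleting both blocks.
\smallskip

In both cases, $\psi^-$ is discrete and does not contain $(\tau,b)$. Put $\Delta=\Delta(\tau,k)$ and $a=kd$. The supports of $\Delta|\cdot|^{s_0}$ and $\Delta|\cdot|^{-s_0}$ are
$$
D=\tau[x-k+1,x],\qquad D^*=\tau[-x,k-1-x],
$$
and $\Sigma(\psi)=D+D^*+\Sigma(\psi^-)$.

\begin{prop}\label{prop 3.3}
Let $\varphi\in L^2_\psi$.

1. If $\{\tau|\cdot|^{-x}\}$ is initial for $\varphi$, then $x\geq\frac12$, $(\tau,2x+1)$ is a block of $\psi$, and the corresponding $D^*$ is initial for $\varphi$.

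2. For every block $(\tau,b)$ with $b\geq2$, we have $\varphi_{D^*}\in\Delta|\cdot|^{-s_0}\rtimes L^2_{\psi^-}$.
\end{prop}

\begin{proof}
All the exponents below occur in $\Sigma(\psi)$, and so they lie in $\frac12\BZ$. Let $S$ be initial for $\varphi$, and suppose that $\varphi_S$ is not square-integrable on $G_{n-c}$. Apply Lemma \ref{lem 3.1}(1) in this variable, and put $B=\sum D_j$. Then $S+B$ is initial for $\varphi$.

Let $\tau_1|\cdot|^y$ be an element of $B$ with $y$ maximal. Then $y\geq0$, and all the exponents in $B$ are at least $-y$. A negative segment which contains $\tau_1|\cdot|^y$ also contains $\tau_1|\cdot|^{-y-1}$, and the latter is not in $B$. Thus, Lemma \ref{lem 3.2} gives
\begin{equation}\label{3.2}
m_S(\tau_1|\cdot|^{-y-1})>m_S(\tau_1|\cdot|^{y}).
\end{equation}

Let $S=\{\tau|\cdot|^{-x}\}$ be initial, so that $x\geq\frac12$, and put $b=2x+1$. If $\varphi_S$ is square-integrable, then $\Sigma(\psi)=\Sigma(\psi')+\{\tau|\cdot|^{x},\tau|\cdot|^{-x}\}$, with $\psi'$ discrete. By \eqref{3.1}, $(\tau,b)$ is a block of $\psi$, we are in Case I, and $S=D^*$.

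If $\varphi_S$ is not square-integrable, then \eqref{3.2} forces $\tau_1=\tau$ and $y=x-1$. By Lemma \ref{lem 3.2}, $S+B=\tau[-x,x-1]+B'$, where $B'$ is a sum of negative segments. Since $e(B')=e(B)\geq0$, $B'$ is empty. Therefore $B=\tau[1-x,x-1]$, and
$$
\Sigma(\psi)=\tau[-x,x]+\tau[1-x,x-1]+\Sigma(\psi').
$$
So we are in Case II, and $S+B=D^*$ is initial. This proves the first part. It also shows that $\varphi_{D^*}$ is square-integrable in Case I.

In Case II, $D^*=\tau[-x,x-1]$ is stable under $y\mapsto-y-1$. Hence \eqref{3.2} fails for $S=D^*$, and $\varphi_{D^*}$ is square-integrable on $G_{n-a}$. It is also square-integrable on $\GL_a$. Otherwise, as in Lemma \ref{lem 3.2}, $D^*$ would be a sum of at least two negative segments, whereas a negative segment containing $\tau|\cdot|^{x-1}$ contains all of $D^*$.

It remains to exclude polynomial factors. We may assume that $\varphi$ is an eigenfunction of the Casimir operator. On $\varphi_{D^*}$, this operator acts as a positive multiple of $\frac{d^2}{dH^2}$, where $H=\log|\det|$, plus an operator which is semisimple on the square-integrable forms of $M_a$. Since $s_0\neq0$, a function $p(H)e^{-s_0H}$, with $p$ a nonzero polynomial, is an eigenfunction of $\frac{d^2}{dH^2}$ only when $p$ is constant. The proposition follows.
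\end{proof}

\subsection{Constant terms of Eisenstein series}
Let $\tau$ be any unitary cuspidal representation, $k\geq1$, and $\pi$ a square-integrable automorphic representation of $G_m(\BA)$. Let $f_s$ be a standard section of $\Delta(\tau,k)|\cdot|^s\rtimes\pi$, and let $E(f,s)$ be its Eisenstein series. The constant terms of $\Delta(\tau,k)$ put the lower exponents first. Hence, by the geometric lemma (\cite{BL24}, Sec. 6), $E(f,s)_{P_c}$ is a finite sum of meromorphic terms, whose supports on $\GL_c$ are
\begin{equation}\label{3.3}
S(s)=S_1(s)+S_2(s)+S_3.
\end{equation}
Here, $S_1(s)$ consists of the $i$ lowest elements in the support of $\Delta(\tau,k)|\cdot|^s$, and $S_2(s)$ consists of the duals of the $j$ highest ones, with $i+j\leq k$. The multiset $S_3$ is empty or initial for a form in $\pi$. When $S_3$ is empty, the term with $i=k$ is $f_s$, and the term with $j=k$ is $M(s)f$. An initial multiset of a Laurent coefficient of $E(f,s)$ at a point $s_0$ is one of the $S(s_0)$.

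\section{The operators $\CN(s,\tau,\pi)$ are holomorphic for $\Re(s)\geq\frac12$}

In this section, we prove Theorem \ref{thm B}. We start with the global input.

\begin{prop}\label{prop 4.1}
Let $\tau$ be unitary, cuspidal and not self-dual, and let $\pi\subset L^2_\psi$. Then the global operator $M(s)$ on $\tau|\cdot|^s\rtimes\pi$ is holomorphic at every real $s_0>0$.
\end{prop}

\begin{proof}
Let $\varphi$ be a nonzero coefficient of the polar part of $E(f,s)$ at $s_0$. Its support contains $\tau|\cdot|^{s_0}$, and no other real twist of $\tau$. Thus, it is not a sum of segments with center zero. It follows that $\varphi$ is not square-integrable, and that $e_1>0$ in Lemma \ref{lem 3.1}(1).

Write $D_1$ as in \eqref{3.3}. By Lemma \ref{lem 3.2}, $e(D_1)>0$ is possible only if $D_1$ contains $\tau|\cdot|^{s_0}$. Then $D_1=\{\tau|\cdot|^{s_0}\}$, since it is a segment. The only term with this support is $f_s$, which has no pole. This is a contradiction, and so $E(f,s)$ is holomorphic at $s_0$.

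Finally, $M(s)f$ is the only term of $E(f,s)_{P_d}$ whose support at $s_0$ is $\{\tau^\vee|\cdot|^{-s_0}\}$. Hence it is holomorphic as well.
\end{proof}

\subsection{Reduction to good parity}
Use \eqref{2.2} and (A3). Then $\CN(s,\tau,\pi)$ is a subquotient of a composition of operators of two kinds. The first kind is $\CN(s+e_i',\delta'_i,\pi_0)$. The second kind is as in (N1), with $y=s+e'_i\pm e_j$ or $y=2s+e'_i+e'_j$. Under either assumption of Theorem \ref{thm B}, we have $\Re(s+e'_i)>0$, and hence $\Re(y)>-\frac12$. So it is enough to prove

\begin{prop}\label{prop 4.2}
Let $\delta$ be a unitary discrete series, $\psi_0$ of good parity, and $\pi_0\in\Pi_{\psi_0}$. Then $\CN(s,\delta,\pi_0)$ is holomorphic for $\Re(s)>0$.
\end{prop}

The local form of \eqref{2.4} shows that $r(s,\delta,\psi_0)^{-1}$ is holomorphic for $\Re(s)>0$. Thus, there is nothing to prove at points where the local operator $M(s)$ is holomorphic.

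Let $v$ be finite. After twisting $\delta$, we may assume that the point in question is real. If $\delta$ is self-dual, we apply (N2). Otherwise, embed $\delta$ and $\pi_0$ in representations induced from supercuspidal ones, and write $M(s)$ as a product of corank one operators. Such an operator can have a pole only where its inducing supercuspidal representation is fixed by the corresponding reflection. By (A3), this does not happen for real $s$.

\subsection{The archimedean case: non-integral points}
Let $F_v$ be $\BR$ or $\BC$. After a shift of $s$, the parameter of $\delta$ is one of the following:
\begin{itemize}
\item a character of $\BR^*$ of order at most two, and then we put $l=0$;
\item the representation of $W_\BR$ induced from $(w/|w|)^l$, $l\geq1$;
\item the character $(w/|w|)^l$ of $\BC^*$, $l\in\BZ$.
\end{itemize}
The infinitesimal character of $\delta|\cdot|^s$ has coordinates $s\pm\frac l2$. Write $\psi_0=\bigoplus_i\phi_i\boxtimes S_{b_i}$, with repetitions, and let $l_i$ be attached to $\phi_i$ in the same way. Over $\BC$, each $\phi_i$ is trivial. Put $\CZ=\BZ$ for symplectic groups, and $\CZ=\frac12+\BZ$ for orthogonal groups. Good parity means that
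\begin{equation}\label{4.1}
\tfrac12(l_i+b_i-1)\in\CZ,\ \ \text{for all } i.
\end{equation}
By (A3), $\pi_0$ embeds in a principal series $\chi_1\times\cdots\times\chi_m\rtimes1$, whose infinitesimal character has coordinates in $\CZ$.

Let $\Re(s_0)>0$, and assume that $s_0+\frac l2\notin\CZ$. On $\delta|\cdot|^s\times\chi_1\times\cdots\times\chi_m\rtimes 1$, the operator $M(s)$ first moves $\delta|\cdot|^s$ past the $\chi_j$, then applies the operator on $\delta|\cdot|^s\rtimes1$, and then moves $\delta^\vee|\cdot|^{-s}$ back. The middle operator converges absolutely, since $\delta$ is tempered. The others are restrictions of products of $\GL_2$-operators, between characters whose exponents do not differ by integers. These have no poles, and so $M(s)$ is holomorphic at $s_0$.

\subsection{The archimedean case: integral points}
Assume now that $s_0>0$ and
\begin{equation}\label{4.2}
s_0+\tfrac l2\in\CZ.
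\end{equation}
We construct global data in three steps. Fix an imaginary quadratic field $F_1$.

\smallskip
\emph{The parameter.} If $\phi_i$ is one-dimensional, let $\tau^0_i$ be a Dirichlet character of order at most two, with component $\phi_i$ at infinity when $F_v=\BR$. If $\phi_i$ is two-dimensional, let $\tau^0_i=\Ind_{F_1}^{\BQ}\mu_i$, where $\mu_i$ is a conjugate self-dual Hecke character of $F_1$, with infinity type $(w/|w|)^{l_i}$. In each case, $\tau_i^0$ is self-dual, of the same type as $\phi_i$. Twisting by even quadratic characters, we arrange that each $\tau_i^0$ is ramified at a prime $p_i$, at which $F_1$ and the other $\tau^0_j$ are unramified.

For symplectic groups, the number of one-dimensional $\phi_i$ is odd, and their $b_i$ are odd. We replace one of the corresponding characters by $\prod\omega_{\tau^0_j}^{b_j}$, the product being over all other indices. It has the right component at infinity, since $\det\psi_0=1$. If there are other one-dimensional $\tau^0_j$, then there are at least two, and the new character is ramified at all of their primes $p_j$. So it differs from each of them.

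Choose a real quadratic field $F_0$, in which all the primes ramified in $F_1$ or in some $\tau_i^0$ split. Put $F'=F_0$ if $F_v=\BR$, and $F'=F_0F_1$ if $F_v=\BC$. Then $F'$ has exactly two infinite places, both with completion $F_v$. The base changes $\tau_i$ of the $\tau_i^0$ to $F'$ are cuspidal, as their archimedean components are discrete series. They are distinct, as $F'$ is unramified at the $p_i$. Thus, $\psi=\boxplus(\tau_i,b_i)$ is a discrete parameter over $F'$, whose localization at each infinite place is $\psi_0$.

We claim that $\epsilon_\psi=1$. For $F_v=\BC$, all the $\tau_i$ are orthogonal. For $F_v=\BR$, consider a symplectic $\tau_i\times\tau_j$. Its local root numbers are $\pm1$, and equal $1$ at unramified places. The other places come in pairs, with equal root numbers. This proves the claim.

\smallskip
\emph{The representation.} Use a Whittaker datum which comes from $\BQ$. Let $\pi_u=\pi_0$ at both infinite places $u$. At a finite place $u$, let $\pi_u$ be the member of $\Pi_{\phi_{\psi_u}}$ with trivial character. The product of the local characters is $\langle\cdot,\pi_0\rangle^2=1=\epsilon_\psi$. By (A1), $\pi=\otimes\pi_u$ occurs in $L^2_\psi$.

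\smallskip
\emph{The inducing cusp form.} If $\delta$ is a character of $\BR^*$, let $\tau^0$ be a Dirichlet character with component $\delta$ at infinity. Otherwise, let $\chi$ be a Hecke character of $F_1$, with infinity type $(w/|w|)^l$. Put $\tau^0=\Ind_{F_1}^\BQ\chi$ if $F_v=\BR$, and $\tau^0=\chi$ if $F_v=\BC$. Fix an odd prime $p$, unramified for all these data. Let $\xi$ be a Dirichlet character whose order and conductor are powers of $p$, and let $\tau$ be the base change to $F'$ of $\tau^0\otimes\xi$. Then $\tau$ is cuspidal, with component $\delta$ at both infinite places. For all but finitely many $\xi$, its central character is not quadratic, and so $\tau$ is not self-dual.

\begin{lem}\label{lem 4.3}
For all but finitely many $\xi$, $r(s,\tau,\psi)$ does not vanish at $s_0$.
\end{lem}

\begin{proof}
Use \eqref{2.4}, and note that $s_0\in\frac12\BZ$. The denominators are evaluated at points larger than $1$, and so they are finite. The function $L(2s,\tau,\rho)$ is a product of Hecke $L$-functions, and it does not vanish at $s_0$, since $2s_0\geq1$. The other numerators are evaluated at points of $\frac12\BZ$. Hence they can vanish only at $\frac12$, that is, when $s_0=\frac{b_i}{2}$.

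In this case, \eqref{4.1} and \eqref{4.2} show that $l-l_i$ is odd. Therefore $L(s,\tau\times\tau_i)$ is a product of functions $L(s,\Ind_{F_1}^\BQ\nu\otimes\xi)$, where the Hecke characters $\nu$ do not depend on $\xi$, and have infinity type $(w/|w|)^{l'}$, with $l'$ odd. Now $\Ind_{F_1}^\BQ\nu$ is generated by a holomorphic newform of even weight $|l'|+1$. Rohrlich's theorem (\cite{R88}; see also \cite{Ka04}, Theorem 13.5) states that, for a newform of even weight, the twisted central value is nonzero for all but finitely many $\xi$ of $p$-power conductor. Only finitely many newforms occur here, and the lemma follows.
\end{proof}

Fix $\xi$ so that $\tau$ is not self-dual and Lemma \ref{lem 4.3} holds. Suppose that $\CN(s,\delta,\pi_0)$ has a pole at $s_0$, on a vector $f_0$. Apply \eqref{2.3} to a decomposable section, which is $f_0$ at both infinite places, and is unramified at the unramified finite places. By Lemma \ref{lem 2.1}, we can choose the remaining components so that their images do not vanish at $s_0$. Then $M(s)f$ has a pole at $s_0$, contrary to Prop. \ref{prop 4.1}. This proves Prop. \ref{prop 4.2}, and with it Theorem \ref{thm B}.

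\section{The pole at $s=s_0$}

Fix a discrete parameter $\psi$ and a block $(\tau,b)$, $b\geq2$. We keep the notation of Sec. 3.2. Let $f_s$ be a standard section of $\Delta|\cdot|^s\rtimes L^2_{\psi^-}$, and let $E_{-j}(f)$ be the coefficient of $(s-s_0)^{-j}$ in $E(f,s)$. In this section, we prove

\begin{thm}\label{thm 5.1}
The series $E(f,s)$ has at most a simple pole at $s_0$, and its residue lies in $L^2_\psi$. There is a constant $\kappa>0$, such that, for all $\varphi\in L^2_\psi$,
\begin{equation}\label{5.1}
\langle E_{-1}(f),\varphi\rangle=\kappa\int_K\int_{M_a(F)\backslash M_a(\BA)^1}f(mk)\overline{\varphi_{D^*}(mk)}\,dm\,dk.
\end{equation}
\end{thm}

The last integral converges by Prop. \ref{prop 3.3}. We denote it by $\langle f,\varphi_{D^*}\rangle$.

\subsection{The polar part is square-integrable}

\begin{lem}\label{lem 5.2}
In \eqref{3.3}, assume that $e(S(s_0))>0$. Then $S_1(s_0)=D$, and $S_2$ is empty. If, moreover, $S(s_0)$ is a segment, then $S_3$ is empty.
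\end{lem}

\begin{proof}
By Lemma \ref{lem 3.2}, $e(S_3)\leq0$. A nonempty $S_2(s_0)$ is $\tau[-x,y]$, with $y\leq x-1$, and so it is negative. If $S_1(s_0)$ is neither empty nor $D$, then we are in Case II, and it is $\tau[1-x,y]$, with $y\leq x-1$. Its center is at most zero. This proves the first assertion.

Assume that $D+S_3$ is a segment. The multiset $S_3$ is a sum of negative segments, and it does not contain $\tau|\cdot|^x$. Hence it contains no larger exponent either. Thus, $D+S_3=\tau[y,x]$, and $y\geq1-x$, as the center is positive. In Case II, this forces $S_3$ to be empty. In Case I, a nonempty $S_3$ would be $\tau[y,x-1]$, with $e(S_3)\geq0$, which is impossible.
\end{proof}

\begin{prop}\label{prop 5.3}
For $j\geq1$, $E_{-j}(f)\in L^2_\psi$.
\end{prop}

\begin{proof}
This form has support $\Sigma(\psi)$. Suppose that it is not square-integrable, and apply Lemma \ref{lem 3.1}(1). If $e_1=0$, then all the centers are zero. By \eqref{3.1}, $D_1$ and $D_1^\vee$ then give the same block of $\psi$ twice, whereas $\psi$ is discrete. If $e_1>0$, then by Lemma \ref{lem 5.2}, the only term of the constant term with support $D_1$ is $f_s$. This term has no pole, and so $D_1$ is not initial for $E_{-j}(f)$. In both cases, we have a contradiction.
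\end{proof}

\subsection{Truncated inner products}
Let $M$ be a standard Levi subgroup of $G_n$, possibly $G_n$ itself. For automorphic forms $\Phi,\Phi'$ on $M(\BA)$, put
$$
J^T_M(\Phi,\Phi')=\int_{M(F)\backslash M(\BA)^1}\Lambda^T\Phi(m)\overline{\Phi'(m)}\,dm,
$$
where $\Lambda^T$ is Arthur's truncation operator \cite{A80}, and $T$ is sufficiently regular. We recall the dependence on $T$ and on translations (\cite{A81}, Sec. 2, 3, and \cite{JLR99}). With suitable measures,
\begin{equation}\label{5.2}
J^{T+X}_M(\Phi,\Phi')=\sum_Q\int_{K_M}\int_{\fa_Q^M}\Gamma_Q(H-T,X)\,J^T_{M_Q}\big(\Phi_Q(e^H\cdot k),\Phi'_Q(e^H\cdot k)\big)\,dH\,dk.
\end{equation}
Here, $K_M=K\cap M(\BA)$, and $Q$ runs over the standard parabolic subgroups of $M$. Arthur's function $\Gamma_Q(\cdot,X)$ has compact support, and the term $Q=M$ is $J^T_M(\Phi,\Phi')$. Assume that $\Phi\overline{\Phi'}$ is invariant under the connected split center at infinity, and let $g\in M(F_v)$, for a finite place $v$. Then $J^T_M(g\Phi,g\Phi')$ is given by the right side of \eqref{5.2}, with $X$ replaced by $-H_0(kg^{-1})$, where $H_0$ is the Harish-Chandra map of the Borel subgroup.

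The integral of $\Gamma_Q(H,X)e^{\langle\nu,H\rangle}$ over $H$ is entire in $\nu$. It is a combination of the $e^{\langle\nu_R,X\rangle}$, $R\supset Q$, with coefficients rational in $\nu$, and it vanishes to order $\dim\fa_Q^M$ at $X=0$. Two consequences follow. First, $J^T_M(\Phi,\Phi')$ is an exponential polynomial in $T$. Its exponents have the form $\lambda+\overline{\lambda'}$, where $\lambda,\lambda'$ are exponents of $\Phi,\Phi'$ along the same standard parabolic subgroup. We call its term with exponent zero the \emph{polynomial part}. Second, let $X_c$ satisfy $\varpi_{c'}(X_c)=\delta_{c,c'}$, and let $T_c$ be the projection of $T$ to $\fa_{P_c}$. Differentiating \eqref{5.2} at $X=0$, we get, with a constant $\kappa_c>0$,
\begin{equation}\label{5.3}
\partial_{X_c}J^T_{G_n}(\Phi,\Phi')=\kappa_c\int_KJ^T_{M_c}\big(\Phi_{P_c}(e^{T_c}\cdot k),\Phi'_{P_c}(e^{T_c}\cdot k)\big)\,dk.
\end{equation}

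Two supports on $M$ are called \emph{dual} if, on each factor of $M$, they are exchanged by $\tau|\cdot|^e\mapsto\tau|\cdot|^{-e}$.

\begin{lem}\label{lem 5.4}
Assume that $\Phi,\Phi'$ have given supports, which are not dual, and that their central exponents satisfy $\lambda+\overline{\lambda'}=0$. Then the polynomial part of $J^T_M(\Phi,\Phi')$ is zero.
\end{lem}

\begin{proof}
Only the restrictions to $M(\BA)^1$ matter, and so we may assume that there are no polynomial factors in the central variables. We use induction on the semisimple rank of $M$.

Let $Q\neq M$, and consider the $Q$-term of \eqref{5.2} as a function of $T$. It is a finite sum of products $p(T_Q)e^{\langle\nu,T_Q\rangle}J^T_{M_Q}(\Psi,\Psi')$. Here, $p$ is a polynomial, $\Psi,\Psi'$ are forms on $M_Q$ with given supports, and $\nu$ is the sum of the central exponents of $\Psi$ and $\overline{\Psi'}$. The last factor depends only on the component of $T$ orthogonal to $\fa_Q$. Only the products with $\nu=0$ can contribute to the polynomial part. The supports of $\Psi,\Psi'$ are not dual, since otherwise those of $\Phi,\Phi'$ would be dual. By induction, the $Q$-term has no polynomial part.

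The same applies to the formula for $J_M^T(g\Phi,g\Phi')$. Hence the polynomial part of $J^T_M$ is independent of $T$, and defines an $M(F_v)$-invariant pairing between the forms with the two given supports. Choose $v$ at which $\Phi,\Phi'$ are unramified, and their generalized Hecke eigenvalues are not adjoint. We see that the pairing of $\Phi$ and $\Phi'$ is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm 5.1}}
Let $\varphi\in L^2_\psi$. By \eqref{5.2},
\begin{equation}\label{5.4}
J^T_{G_n}(E(f,s),\varphi)=\sum_\nu p_\nu(s,T)e^{\langle\nu(s),T\rangle}.
\end{equation}
The sum is over finitely many distinct affine functions $\nu(s)$, real for real $s$. The $p_\nu$ are polynomial in $T$ and meromorphic in $s$.

By Prop. \ref{prop 5.3}, $J^T_{G_n}(E_{-j}(f),\varphi)$ tends to $\langle E_{-j}(f),\varphi\rangle$, as $T$ goes to infinity along regular rays. So this inner product is its polynomial part. It is therefore the coefficient of $(s-s_0)^{-j}$ in the sum of those terms of \eqref{5.4} for which $\nu(s_0)=0$. We compute these terms.

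For generic $s$, the supports of $E(f,s)$ and $\varphi$ are not dual. By Lemma \ref{lem 5.4}, the term with $\nu$ identically zero vanishes.

Let $\nu(s_0)=0$, with $\nu$ not identically zero. Then $\nu$ is the sum of an exponent of $E(f,s)$ and an exponent of $\varphi$, along a proper standard parabolic subgroup. Let $\GL_c$ be the first factor of its Levi part. The exponent of $\varphi$ on this factor is negative, and hence that of $E(f,s)$ is positive at $s_0$. By Lemma \ref{lem 5.2}, this factor carries the whole support of $\Delta|\cdot|^s$, and the exponents on the other factors do not depend on $s$. Thus, $c\geq a$, and
$$
\nu(s)=(s-s_0)\tfrac ac\,\varpi_c .
$$
Compare the coefficients of $e^{\langle\nu(s),T\rangle}$ in \eqref{5.3}. We find that
\begin{equation}\label{5.5}
\big(\partial_{X_c}+(s-s_0)\tfrac ac\big)\,p_\nu(s,T)
\end{equation}
is $\kappa_c$ times a sum of polynomial parts of truncated inner products on $M_c$, integrated over $K$. Each of them pairs a term of $E(f,s)_{P_c}$ with a component $\varphi_S$, such that the central exponents add up to $\nu(s)$. By Lemma \ref{lem 5.2} again, the support of this term on $\GL_c$ is that of $\Delta|\cdot|^s$, plus some $S_3$. Twist the term by $|\cdot|^{-(s-s_0)a/c}$. This does not change its restriction to $M_c(\BA)^1$, and now the central exponents cancel.

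If $c>a$, then $S_3$ is not empty, and the twisted support varies with $s$. For generic $s$, it is not dual to any $S$. By Lemma \ref{lem 5.4}, \eqref{5.5} is zero, and hence $p_\nu=0$.

If $c=a$, then the term is $f_s$, and the twisted support is $D$. By Lemma \ref{lem 5.4}, only $S=D^*$ contributes. Both $f$ and $\varphi_{D^*}$ are square-integrable on $M_a$, and so \eqref{5.5} is equal to $\kappa_a\langle f,\varphi_{D^*}\rangle$. Therefore
$$
p_\nu(s,T)=\frac{\kappa_a\langle f,\varphi_{D^*}\rangle}{s-s_0}.
$$

Taking $j=1$, we get \eqref{5.1}. For $j\geq2$, we get that $E_{-j}(f)$ is orthogonal to $L^2_\psi$. It is then zero, by Prop. \ref{prop 5.3}. This proves the theorem.

\section{The residual spectrum}

In this section, we prove Theorem \ref{thm A}. For every block $(\tau,b)$ of $\psi$ with $b\geq2$, let $\CR_{\tau,b}$ be the space of all the residues $E_{-1}(f)$ in Theorem \ref{thm 5.1}.

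\subsection{The residues span the residual spectrum}

\begin{prop}\label{prop 6.1}
The sum of the spaces $\CR_{\tau,b}$ is the orthogonal complement of the cusp forms in $L^2_\psi$. The map $\varphi\mapsto\varphi_{\{\tau|\cdot|^{-x}\}}$ is injective on $\CR_{\tau,b}$.
\end{prop}

\begin{proof}
By \eqref{5.1} and Prop. \ref{prop 3.3}(2), $\varphi\in L^2_\psi$ is orthogonal to $\CR_{\tau,b}$ iff $\varphi_{D^*}=0$. Cusp forms have this property. A form which is not cuspidal has an initial multiset with one element. By Prop. \ref{prop 3.3}(1), it has $\varphi_{D^*}\neq0$, for some block. Since $L^2_\psi$ is admissible, the first assertion follows.

A nonzero $\varphi\in\CR_{\tau,b}$ is not orthogonal to itself, and hence $\varphi_{D^*}\neq0$. Taking a further constant term of $\Delta|\cdot|^{-s_0}$, we see that $\{\tau|\cdot|^{-x}\}$ is initial for $\varphi$.
\end{proof}

It remains to compute the image of this injective map. We use the following remark. By Prop. \ref{prop 3.3}(1),
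\begin{equation}\label{6.1}
\{\tau|\cdot|^{-x}\}\ \text{is not initial for any form in}\ L^2_{\psi^-}.
\end{equation}

\begin{lem}\label{lem 6.2}
Let $\mu$ be the sum of the orders of vanishing at $\frac12$ of the $L(s,\tau\times\tau')$, over the blocks $(\tau',b-1)$ of $\psi$. Then the order of $r(s,\tau,\psi^-)$ at $s=x$ is $\mu-1$ in Case I, and $\mu$ in Case II.
\end{lem}

\begin{proof}
Use \eqref{2.4}. The denominators are evaluated at points larger than $1$, where they are finite and nonzero. The factor $L(2s,\tau,\rho)$ has a simple pole at $x$ if $b=2$, and is finite and nonzero if $b>2$. A block $(\tau',b')$ of $\psi^-$ gives a numerator evaluated at $\frac{b-b'}{2}$. It can vanish only when $b'=b-1$, and these blocks are the same in $\psi$ and in $\psi^-$. It has a pole only for the blocks $(\tau,b)$ and $(\tau,b-2)$. The first of these is not in $\psi^-$. The second is in $\psi^-$ exactly in Case I with $b>2$.
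\end{proof}

Note that the block $(\tau,b)$ is free iff $\mu=0$.

\subsection{Case I}
By \eqref{3.3} and \eqref{6.1},
$$
E_{-1}(f)_{\{\tau|\cdot|^{-x}\}}=\Res_{s=x}M(s)f.
$$
Use \eqref{2.3}, Theorem \ref{thm B} and Lemma \ref{lem 6.2}. If $(\tau,b)$ is not free, then this residue is zero, and so $\CR_{\tau,b}=0$. If it is free, then on each summand $\pi'$ of $L^2_{\psi_{\tau,b}}$, the residue is a nonzero multiple of $\otimes_v\CN(x,\tau_v,\pi'_v)$. With Prop. \ref{prop 6.1} and (A1), this gives \eqref{1.1}.

\subsection{Case II}
Put $\Delta'=\Delta(\tau,b-2)$. Let $E(\Phi,u,t)$ be the Eisenstein series attached to a standard section $\Phi$ of
$$
\tau|\cdot|^{x+u}\times\Delta'|\cdot|^t\rtimes L^2_{\psi^-}.
$$
It can be formed in stages, in two ways.

First, form the Eisenstein series on $\GL_a$, induced from $\tau|\cdot|^{x+u}\times\Delta'|\cdot|^t$. It has a simple pole along $u=t$, and its residues generate $\Delta|\cdot|^{\frac12+t}$. This is the right-most pole in \cite{GS24}, with $m_1=1$, $m_2=b-2$; see also \cite{MW89}. We get a surjection $q$ onto the standard sections of $\Delta|\cdot|^{s}\rtimes L^2_{\psi^-}$, such that
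\begin{equation}\label{6.2}
\Res_{u=t}E(\Phi,u,t)=E(q\Phi,\tfrac12+t).
\end{equation}
This holds for large $\Re(t)$, and then for all $t$, by continuation.

Second, form the Eisenstein series $E'(\cdot,t)$ on $G_{n-d}$, induced from $\Delta'|\cdot|^t\rtimes L^2_{\psi^-}$. It is holomorphic at $t=0$, and its values there form $\CA_{\psi_{\tau,b}}$. Consider the constant term of $E(\Phi,u,t)$ along $P_d$. The exponents of $\Delta'$ lie in $[1-x,x-1]$. By this and \eqref{6.1}, only one term has support $\{\tau|\cdot|^{-x}\}$ at $u=t=0$. It is
$$
E'(M(u,t)\Phi,t),
$$
where $M(u,t)$ replaces $\tau|\cdot|^{x+u}$ with $\tau|\cdot|^{-x-u}$.

We have $M(u,t)=r(u,t)\,\CN(u,t)$, up to a unit, where
$$
r(u,t)=r(x+u,\tau,\psi^-)\prod_{\pm}\frac{L(1+u\pm t,\tau\times\tau)}{L(b-1+u\pm t,\tau\times\tau)}=\frac{h(u,t)}{(u-t)(u+t)}.
$$
Since $b\geq3$, Lemma \ref{lem 6.2} shows that $h$ is holomorphic at $(0,0)$, and that $h(0,0)\neq0$ iff $(\tau,b)$ is free.

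The normalized operator $\CN(u,t)$ first moves $\tau|\cdot|^{x+u}$ past $\Delta'|\cdot|^t$. Then it applies the operators $\CN(x+u,\tau_v,\pi_v^-)$, for $\pi^-\subset L^2_{\psi^-}$, and then it moves $\tau|\cdot|^{-x-u}$ back. Since $x\geq1$, it is holomorphic at $(0,0)$, by (N1) and Theorem \ref{thm B}. Take the residue along $u=t$, and then at $t=0$. By \eqref{6.2}, we get, up to a nonzero constant,
$$
E_{-1}(q\Phi)_{\{\tau|\cdot|^{-x}\}}=\tfrac12\,h(0,0)\,E'(\CN(0,0)\Phi,0).
$$

If $(\tau,b)$ is not free, we conclude that $\CR_{\tau,b}=0$. Assume that it is free. The local factors of $\CN(0,0)$ are normalized by the parameter $\psi_{\tau,b}$. Standard intertwining operators are functorial in the inducing representation, and so $\CN(0,0)$ commutes with the surjection
$$
E'(\cdot,0):\ \Delta'\rtimes L^2_{\psi^-}\longrightarrow\CA_{\psi_{\tau,b}}.
$$
Hence the image of $\CR_{\tau,b}$ is the image of the normalized operator on $\tau|\cdot|^x\rtimes\CA_{\psi_{\tau,b}}$. With Prop. \ref{prop 6.1} and (A2), this gives \eqref{1.1}. The proof of Theorem \ref{thm A} is complete.

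\section{Cuspidality of representations with a strong lift}

\begin{proof}[Proof of Theorem \ref{thm C}]
If $\psi$ has no free block, then $\pi$ is cuspidal, by Theorem \ref{thm A}. Let $(\tau,b)$ be free, and put $\psi'=\psi_{\tau,b}$. By (A1) and (A4), $\pi$ occurs once in $L^2_\psi$. So it is enough to show that it occurs in $\CR_{\tau,b}$.

We have $\phi_{\psi_v}=\phi_{\psi'_v}\oplus\tau_v|\cdot|^x\oplus\tau_v|\cdot|^{-x}$. Since $x\geq\frac12$, \eqref{2.2} shows that these two Langlands parameters have the same bounded part. Let $\sigma_v$ be the tempered representation in the Langlands data of $\pi_v$. Let $\pi'_v$ be the member of $\Pi_{\phi_{\psi'_v}}$ attached to the same $\sigma_v$. By Theorem \ref{thm B} and Lemma \ref{lem 2.1}, $\pi_v$ is a subquotient of $\Im\,\CN(x,\tau_v,\pi'_v)$.

We check that $\pi'=\otimes\pi'_v$ lies in $\Pi(\psi')$. Let $z$ be the generator attached to a block $(\tau_i,b_i)$, of either parameter. If $b_i$ is even, this block does not contribute to the bounded part of the local Langlands parameter. If $b_i$ is odd, it contributes one copy of the bounded part of $\tau_{i,v}$. By (A4), the value at $z$ of the local character depends only on $\sigma_v$, $\tau_i$ and the parity of $b_i$. Thus, the characters of $\pi'$ and $\pi$ agree on corresponding generators.

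The same is true for $\epsilon_{\psi'}$ and $\epsilon_\psi$. Indeed, in \eqref{2.1}, the numbers $\min(b,b_j)$ and $\min(b-2,b_j)$ have the same parity, unless $b_j=b-1$. In that case, $L(\frac12,\tau\times\tau_j)\neq0$, and hence $\epsilon(\frac12,\tau\times\tau_j)=1$.

We conclude that $\pi'\in\Pi(\psi')$. By \eqref{1.1}, $\pi$ is a subquotient of the semisimple module $\CR_{\tau,b}$. This proves the theorem.
\end{proof}

\begin{cor}\label{cor 7.1}
Let $\pi\subset L^2_\psi$ be cuspidal, with a strong lift, and let $b$ be the largest of the $b_i$. Then
$$
N\geq\frac{b(b+1)}{2}+\Big\lfloor\frac{b^2}{4}\Big\rfloor\geq\frac{3b^2}{4}.
$$
At an unramified place with residue field of order $q_v$, every eigenvalue $\alpha$ of the Satake parameter of $\pi_v$ satisfies $|\alpha|<q_v^{\sqrt{N/3}}$.
\end{cor}

\begin{proof}
By Theorem \ref{thm C}, $\psi$ has a block $(\tau_j,j)$, for each $1\leq j\leq b$. For one of the two parities of $j$, the $\tau_j$ are symplectic, and so they have degree at least two. The sum of the $j\leq b$ of a given parity is at least $\lfloor b^2/4\rfloor$. This gives the first assertion. By \eqref{2.2}, $\log_{q_v}|\alpha|<\frac{b-1}{2}+\frac12=\frac b2\leq\sqrt{N/3}$.
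\end{proof}

\end{document}
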